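\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\let\vf=\varphi
\let\vt=\vartheta
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bn}{\mathbf n}
\newcommand{\st}[1]{\langle #1\rangle}

\begin{document}
\title{Linear response for driven Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The steady state of a finite horizon Sinai billiard driven by a small force is known to respond linearly at zero force. At nonzero force it was only known to vary H\"older continuously. We prove that linear response persists away from equilibrium, on every smooth table and without any transversality assumption. More precisely, along any smooth one-parameter family of small forces, SRB averages are absolutely continuous, they are differentiable outside a set of parameters of Hausdorff dimension less than one, and their derivative is given by an exponentially convergent formula. In particular, the current of the thermostatted Lorentz gas with circular scatterers is differentiable at almost every small electric field. The result is due to the square root singularity at grazing collisions, which forces Fourier decay along the singularity set.
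\end{abstract}
\maketitle

\section{Introduction}

Let $(T_t)$ be a family of chaotic maps, each with a unique \emph{physical} measure $\mu_t$, that is, an invariant probability which describes time averages on a set of positive volume. The family is statistically stable if $t\mapsto\mu_t$ is continuous. It has \emph{linear response} at $t$ if
\[
\mu_{t+h}(\phi)=\mu_t(\phi)+h\,\dot\mu_t(\phi)+o(h)
\]
for smooth observables $\phi$.

Linear response holds for smooth uniformly hyperbolic systems \cite{R1} and for some partially hyperbolic ones \cite{D2}. For piecewise expanding unimodal maps it typically fails \cite{BS,B}. Bahsoun and Galatolo \cite{BG} found that a cusp at the turning point restores it (see also \cite{ORR}), and they suggested that singularities might play a similar role for billiards.

The basic test case is the periodic Lorentz gas in an electric field $E$ with a Gaussian thermostat. Chernov, Eyink, Lebowitz and Sinai \cite{CELS} proved that its current is differentiable at $E=0$. This was extended to other forces in \cite{C2,CZZ}, and Canestrari \cite{Ca} recently treated the opening of a hole. All these results differentiate at a system which preserves the Liouville measure. For $E\ne0$ the steady state is singular, and to our knowledge the best available regularity is the H\"older continuity proved by Demers and Zhang \cite{DZ}. Bonetto, Daems and Lebowitz \cite{BDL} observed a very irregular derivative numerically and argued against differentiability. For the related diffusion matrix, Chernov and Dolgopyat \cite{CD} obtained a log-Lipschitz bound. For Lozi maps, Wormell \cite{W} reduced the convergence of the response formula to a conjectural mixing property of the SRB measure conditioned on the singularity set. Linear response at nonzero field is Problem 8.9 in the survey of Demers and Liverani \cite{DL}.

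In this paper we prove linear response for almost every small field, on every smooth finite horizon table. The same holds along any smooth family of small forces, and the exceptional parameters form a set of dimension less than one. We do not prove that this set is empty.

The derivative of a finite time average is the sum of a bulk term, which is controlled by mixing, and integrals over the trajectories that graze a scatterer. Each of these integrals correlates the distant past of a tangency with its distant future. When the force varies, past and future slide along each other, and the integrand carries their relative speed as a factor. This factor is the reason why no transversality is needed. The integral is then locally a convolution, which is small for most parameters if the future has no large Fourier coefficient. We prove this Fourier decay using the square root singularity of the billiard map.

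Several ideas come from earlier work. The role of grazing terms was identified in \cite{CD}, and that of conditional mixing in \cite{R2,W}. Deducing Fourier decay from non-concentration of derivatives goes back to Kaufman \cite{K}. Our non-concentration lemma is a non-integrability estimate in the spirit of \cite{D1,TZ}, and Leclerc \cite{L} has used estimates of that kind to obtain Fourier decay for smooth attractors. The description of orbits by tridiagonal matrices is classical \cite{MM}.

Section \ref{sec2} introduces the billiards and states Theorem \ref{main}, which is proved in Section \ref{sec3}. Section \ref{sec4} applies it to the thermostatted Lorentz gas, and Section \ref{sec5} discusses what remains open.

\section{Family of billiards and statement of the main result}\label{sec2}

Put $\bn(\theta)=(\cos\theta,\sin\theta)$ and $\bn^\perp=\bn'$. A particle moves on $\mathbb T^2$ outside finitely many scatterers and reflects elastically. Between collisions it obeys
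\[
\dot q=\bn(\theta),\qquad \dot\theta=f(q,\theta).
\]
We call $f$ the force, and make the following assumptions.
\begin{enumerate}
\item[(A1)] The scatterers are disjoint closed convex sets, with $C^\infty$ boundaries of positive curvature.
\item[(A2)] The straight segments which avoid the interiors of the scatterers have bounded length.
\item[(A3)] $f=f_t$, $t\in[0,1]$, is a $C^\infty$ family contained in a small neighbourhood $\cU$ of $0$ in $C^\infty(\mathbb T^2\times\mathbb S^1)$.
\end{enumerate}
We parametrise each boundary by the angle $s$ of its outer normal, and write $R(s)$ for the radius of curvature. A collision is a point $x=(s,\vf)$ with $|\vf|\le\pi/2$, the outgoing velocity being $\bn(s+\vf)$. Let $M$ be the space of collisions and $T_t:M\to M$ the billiard map. Put $\rho=R\cos\vf$, and let $m$ be the probability proportional to $\rho\,ds\,d\vf$. For small $\cU$, the map $T_t$ has a unique SRB measure $\mu_t$, which is physical \cite{C1,DZ}.

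An \emph{observable} $\phi_t$ is either a function $\psi\in C^\infty(M)$, or the integral of a function $\psi\in C^\infty(\mathbb T^2\times\mathbb S^1)$ along the flight from $x$ to $T_tx$. The steady state of the flow is given by $\hat\mu_t(\psi)=\mu_t(\phi_t)/\mu_t(\ell_t)$, where $\phi_t$ is this integral and $\ell_t$ is the flight time.

\begin{theorem}\label{main}
Assume (A1) and (A2), and let $1\le p<\infty$. There are a neighbourhood $\cU$ and a number $d_0<1$ with the following property. For every family satisfying (A3) there is a set $\mathcal E\subset[0,1]$, of Hausdorff dimension at most $d_0$, such that for every observable:
\begin{enumerate}[(a)]
\item $t\mapsto\mu_t(\phi_t)$ is absolutely continuous, with derivative in $L^p$;
\item it is differentiable at every $t\notin\mathcal E$, and
\begin{equation}\label{resp}
\frac{d}{dt}\mu_t(\phi_t)=\lim_{n\to\infty}\frac d{dt}\int\phi_t\circ T_t^n\,dm .
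\end{equation}
\end{enumerate}
The convergence is exponential, both at each $t\notin\mathcal E$ and in $L^p[0,1]$. The function $t\mapsto\hat\mu_t(\psi)$ also belongs to $W^{1,p}$ and is differentiable off $\mathcal E$.
\end{theorem}

The derivatives on the right of \eqref{resp} exist at every $t$. They are computed in Lemma \ref{formula}.

\section{Proof of Theorem \ref{main}}\label{sec3}

Subsections \ref{ss1}--\ref{ss3} prepare the geometry. Subsections \ref{ss4} and \ref{ss5} concern a fixed force and prove the Fourier decay. The response is derived in Subsection \ref{ss6}.

We usually omit $t$. Let $J$ be the Jacobian of $T$ with respect to $m$, let $J_n$ be that of $T^n$, and let $\sigma=\sup|\log J|$, the supremum being also over $f\in\cU$. Then $\sigma\to0$ as $\cU$ shrinks. The constants $C,c>0$ and $\vt\in(0,1)$ remain valid when $\cU$ is shrunk. Multiplicative constants may depend on $\|\psi\|_{C^2}$ and on bounds for the $t$-derivatives of $f_t$, but exponential rates never do.

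\subsection{Classical results}\label{ss1}
Unstable curves are graphs of bounded length and curvature, with slopes $d\vf/ds$ in a fixed compact subset of $(0,\infty)$. Stable curves are their images under $\vf\mapsto-\vf$. A curve is \emph{homogeneous} if it lies in one of the strips $\mathbb H_k=\{(k+1)^{-2}<\pi/2-|\vf|\le k^{-2}\}$, $k\ge k_0$, or in the remaining central strip. The \emph{components} of $T^nW$ are its maximal smooth subcurves whose preimages up to time $n$ are homogeneous. Put $\cL h=(h/J)\circ T^{-1}$.

Parts (a) and (b) of the next lemma are due to Chernov \cite{C1,C2}; see also \cite[Chapters 5 and 7]{CM}. Part (c) is from \cite{DZ,DRZ}.

\begin{lemma}\label{known}
If $\cU$ is small, the following hold uniformly for $f\in\cU$, with a suitable choice of the class of unstable curves.
\begin{enumerate}[(a)]
\item The singularities of $T$ cut an unstable curve $W$ into boundedly many pieces. If $W$ is homogeneous, the components $W_i$ of $T^nW$ are unstable curves on which $T^{-n}$ has bounded distortion, and
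\[
\sum_i|T^{-n}W_i|/|W_i|\le C(\vt^n+|W|).
\]
\item For every unstable curve $W$ and $\psi\in C^1(M)$,
\[
\Big|\frac1{|W|}\int_W\psi\circ T^n-\mu(\psi)\Big|\le C|W|^{-C}\vt^n\|\psi\|_{C^1}.
\]
\item There is a Banach space of distributions containing $C^1(M)$ on which $\|\cL^nh-\mu\int h\,dm\|\le C\vt^n\|h\|$. For $\psi\in C^1$ and every homogeneous stable curve $W$, the quantities $\|\psi h\|$, $|\int\psi h\,dm|$ and $|\int_W\psi h|$ are at most $C\|\psi\|_{C^1}\|h\|$. Moreover $\mu\to m$ weakly as $f\to0$.
\end{enumerate}
\end{lemma}

By approximation and (a), part (b) extends to our observables. Reversing time replaces $f$ by $-f(q,\theta+\pi)$, so every statement has a counterpart for $T^{-1}$.

\subsection{Continuation of orbits}\label{ss2}
Lift the table to the plane. The \emph{itinerary} of an orbit $x_l=(s_l,\vf_l)$ is the sequence of scatterers it hits, up to translation.

Two boundary points on distinct scatterers, at bounded distance, are joined by a unique short free trajectory if obstacles are ignored. Hence $\vf_l$, $\vf_{l+1}$, $J(x_l)$ and $\phi(x_l)$ are smooth functions of $(s_l,s_{l+1},t)$, \emph{including at grazing}. Sliding one endpoint along the trajectory does not change the direction at the other. Therefore
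\begin{equation}\label{flight}
d\vf_l=-\alpha_l\,ds_l-b_l\rho_{l+1}\,ds_{l+1},\qquad
d\vf_{l+1}=\tilde\alpha_l\,ds_{l+1}+\tilde b_l\rho_l\,ds_l,
\end{equation}
with smooth coefficients. For $f=0$ and a flight of length $\ell_l$,
\[
b_l=\tilde b_l=1/\ell_l,\qquad \alpha_l=1+\rho_l/\ell_l,\qquad\tilde\alpha_l=1+\rho_{l+1}/\ell_l .
\]
For small $f$ the coefficients are close to these, together with their derivatives. When $\vf_l=\pm\pi/2$ we have $\alpha_l=1\mp Rf$, which does not depend on $s_{l+1}$.

Along the iterates of a curve, the slopes $e_l=d\vf_l/ds_l$ satisfy
\begin{equation}\label{ric}
\frac{ds_{l+1}}{ds_l}=-\frac{e_l+\alpha_l}{b_l\rho_{l+1}},\qquad
e_{l+1}=\tilde\alpha_l-\frac{b_l\tilde b_l\rho_l\rho_{l+1}}{e_l+\alpha_l}.
\end{equation}
If $e_0\ge0$, then $\frac12\le e_l\le C$ for $l\ge1$, and $\max(b_l,\tilde b_l)\rho_l\le\vt(e_l+\alpha_l)$. Consequently, for $i<j$,
\begin{equation}\label{hyp}
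|ds_j/ds_i|\ge c\,\vt^{-(j-i)},\qquad|\partial e_j/\partial e_i|\le C\vt^{j-i},
\end{equation}
where the last derivative is taken at fixed positions.

The \emph{clearance} of an orbit segment is the minimum of the numbers $\cos\vf_l$ and of the distances from each flight to the scatterers other than the two it joins. For an orbit issued from $\partial M$, the initial tangency is not counted.

A function $\Psi$ of an orbit segment and of $t$ is \emph{localised at $k$}, with constant $\Gamma$, if $|\Psi|\le\Gamma$ and the following holds. Whenever two segments have the same itinerary during $[k-l,k+l]$, and their positions there and their parameters differ by at most $r$, the two values of $\Psi$ differ by at most $\Gamma(\vt^l+r)$. Sums and products of such functions are again localised.

\begin{lemma}\label{cont}
\begin{enumerate}[(a)]
\item A segment $x_i,\dots,x_j$ of clearance at least $\eps$ belongs to a locally unique smooth family of segments with the same itinerary and clearance at least $\eps/2$, parametrised by $(s_i,s_j,t)$ in a cube of side $c\eps$. The partial derivatives of the $s_l$, of each order, are bounded independently of $\eps$ and $j-i$, and
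\[
|\partial s_l/\partial s_i|\le C\vt^{l-i},\qquad|\partial s_l/\partial s_j|\le C\vt^{j-l}.
\]
The same holds if, instead of prescribing $s_i$, one requires $x_i$ to lie on a smooth curve of nonnegative slope, which may depend on a parameter.
\item In both cases $\partial_ts_k$ is localised at $k$.
\item In the coordinates $(s_0,s_N)$ the measure $m$ has a density $W$ with
\[
\partial_t\log W=\sum_{k=0}^N\big(\Psi_k-\tan\vf_k\,\partial_t\vf_k\big),
\]
where $\Psi_k$ is localised at $k$, with a uniform constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Equating the two expressions for $\vf_l$ gives a system $\mathcal F_l(s_{l-1},s_l,s_{l+1},t)=0$, $i<l<j$. By \eqref{flight} its Jacobian matrix $A$ is tridiagonal, with
\[
A_{ll}=\tilde\alpha_{l-1}+\alpha_l,\qquad A_{l-1,l}=b_{l-1}\rho_l,\qquad A_{l+1,l}=\tilde b_l\rho_l .
\]
Starting on a curve adds an equation with diagonal entry $e_i+\alpha_i$. The entries are bounded, and in each column the diagonal entry exceeds the sum of the others by at least $\frac12$. A Neumann series gives $|(A^{-1})_{kl}|\le C\vt^{|k-l|}$, uniformly up to grazing. The clearance is a Lipschitz function of the positions, so the implicit function theorem in the supremum norm gives (a).

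The identity $A^{-1}-\tilde A^{-1}=A^{-1}(\tilde A-A)\tilde A^{-1}$ shows that $(A^{-1})_{k,k'}$ is localised at $k$ for $|k-k'|\le1$. With $\partial_ts=-A^{-1}\partial_t\mathcal F$ it also gives (b).

At fixed $s_0$ we have $|d\vf_0|=b_0\rho_1|ds_1|$, and Cramer's rule gives $|ds_1/ds_N|$. Thus, up to a constant factor,
\begin{equation}\label{W}
W=\frac{\rho_0\cdots\rho_N\;b_0\cdots b_{N-1}}{\det A}.
\end{equation}
Since $\partial_t\log\det A=\operatorname{tr}(A^{-1}\partial_tA)$, (c) follows.
\end{proof}

\begin{lemma}\label{circle}
Let $x_0$ run over a circle $\{\vf=\mathrm{const}\}$, with parameter $u=s_0$, and let $0<r\le1$.
\begin{enumerate}[(a)]
\item If a set meets every unstable curve in length at most $r$, then for $j\ge1$ it contains $x_j$ only for a set of $u$ of measure at most $Cr$. The segment $x_0,\dots,x_N$ has clearance less than $r$, not counting $\cos\vf_0$, only for a set of measure at most $CNr$.
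\item $\displaystyle\int\prod_{j=1}^N\big(1+\mathbf 1_{\{\cos\vf_j\le r\}}(\cos\vf_j)^{-1/4}\big)\,du\le C(1+Cr^{1/4})^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a component of the $j$-th image the weight $\sup|du/ds_j|$. By \eqref{ric}, the first image of a circle or of an unstable curve has boundedly many components in $\mathbb H_k$, each contracted by $O(k^{-2})$ under $T^{-1}$. So the total weight is bounded at time $1$. By Lemma \ref{known}(a), iterating any collection of components multiplies its weight by at most $C$. This gives the first claim of (a). The second follows, because the distance from a flight to a third scatterer, when small, has derivative bounded away from zero along circles and unstable curves.

Now retain at some step only the components where $\cos\vf\le r$, counted with the factor $(\cos\vf)^{-1/4}$. This multiplies the weight by at most $C\sum_{k\ge cr^{-1/2}}k^{-3/2}\le Cr^{1/4}$. Expanding the product gives (b).
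\end{proof}

\subsection{Good tangencies}\label{ss3}
From now on $u\in\partial M$ is a tangency, parametrised by its normal angle, and $x_j=T^ju$ for $j\in\mathbb Z$. Primes denote derivatives in $u$. Put $\Lambda_j=|s_j'|$ and, for $j\ge1$,
\[
D_j=\sum_{l=1}^j\frac{\Lambda_l}{\cos\vf_l},\qquad
\omega_j=\frac{J_j}{\rho_j\Lambda_j^2\,(e_j+\alpha_j)} .
\]

\begin{lemma}\label{der}
For each $r\ge1$ we have $|s_j^{(r)}|+|e_j^{(r)}|\le C_r\Lambda_jD_j^{r-1}$. The $r$-th derivatives of $\log\Lambda_j$, $\log\rho_j$ and $\log J_j$ are at most $C_rD_j^r$. Consequently $|\omega_j^{(r)}|\le C_r\omega_jD_{j+1}^r$.
\end{lemma}

\begin{proof}
We use induction on $r$, and the bound $\sum_{l\le j}\Lambda_l\le C\Lambda_j$. Suppose the estimate for the $s_l$ holds up to order $r$. Differentiating the recursion for $e_l$ gives
\[
e_{l+1}^{(r)}=\frac{\partial e_{l+1}}{\partial e_l}\,e_l^{(r)}+O(\Lambda_{l+1}D_{l+1}^{r-1}),
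\]
and \eqref{hyp} yields the estimate for $e_j^{(r)}$. By \eqref{ric}, the $r$-th derivatives of $\log\rho_l$ and $\log(\Lambda_l/\Lambda_{l-1})$ are then $O(\Lambda_lD_l^{r-1}/\cos\vf_l)$. The same is true of $\log(J_l/J_{l-1})$. Summing over $l$ gives the bounds for the logarithms, and hence the bound for $s_j^{(r+1)}$.
\end{proof}

We use small parameters $\kappa_0,\kappa,\eta_0,\beta,\gamma,\eta$. They are chosen in this order, each small in terms of the previous ones, and $\cU$ is chosen last. In particular $\sigma\le\eta$. Let $\lambda$ be the Lyapunov exponent of the billiard map without force. For a large integer $N$ put
\[
\eps=e^{-\eta N},\qquad\delta=e^{-\gamma N},\qquad\st a=\lfloor a\gamma N/\lambda\rfloor,
\]
so that $e^{-\lambda\st a}$ is comparable to $\delta^a$. We write $X\preceq Y$, or $X=O^*(Y)$, if $|X|\le C\eps^{-C}Y$ with an absolute exponent $C$, and $X\approx Y$ if $X\preceq Y\preceq X$. Such factors are negligible against the powers of $\delta$ that occur below. Let $\eps_*=\eps^{C_0}$, where $C_0$ is a large absolute constant.

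A time $j$ is \emph{clean} for $u$ if
\[
\kappa<\cos\vf_{j+1}<2\kappa,\qquad
\cos\vf_i>\kappa_0\vt^{|i-j|/20}\quad\text{for }1\le i\le N,\ i\ne j+1 .
\]
We call $u$ \emph{good} if:
\begin{enumerate}
\item[(G1)] its orbit has clearance at least $\eps$ during $[-N,N]$;
\item[(G2)] $\big|\log\Lambda_j-\lambda|j|\big|\le\eta N$ for $|j|\le N$;
\item[(G3)] any $\st1$ consecutive times in $[1,N]$ include $c_0\kappa^2\st1$ clean times.
\end{enumerate}

\begin{lemma}\label{good}
There are $\kappa_0,c_0>0$, depending only on the table, such that for any choice of the remaining parameters the tangencies which are not good have measure at most $Ce^{-c_1N}$, provided $\cU$ is small. Here $0<c_1\le\eta$.
\end{lemma}

\begin{proof}
Lemma \ref{circle}(a) deals with (G1). For the other conditions we show that, given $\beta_1>0$ and $\psi\in C(M)$, there is $r>0$ such that outside a set of measure $Ce^{-cN}$
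\begin{gather}
\sum_{j=1}^N\mathbf 1_{\{\cos\vf_j\le r\}}\log\frac1{\cos\vf_j}\le\beta_1N,\label{UI}\\
\Big|\sum_{i<l\le j}\big(\psi(x_l)-m(\psi)\big)\Big|\le\beta_1N\quad\text{for all }0\le i<j\le N.\label{LD}
\end{gather}
The first bound follows from Lemma \ref{circle}(b) and Markov's inequality.

For the second we may assume $\psi\in C^1$ and $j-i\ge cN$. Let $\tilde\cL h=J\cdot h\circ T$ be the transfer operator of $T^{-1}$, and let $\tilde\mu$ be its SRB measure. Put $h=\exp a\big(\psi-m(\psi)-\beta_1/2\big)$. For small $a>0$ and small $\cU$, $\tilde\mu(h)$ is bounded below $1$. The operator $h\tilde\cL^{n_0}$ is within $C\vt^{n_0}$ of a rank one operator with eigenvalue $\tilde\mu(h)$. So for large $n_0$ its $K$-th power has norm at most $Ce^{-cK}$. Lemma \ref{known}(c) for $T^{-1}$, summed over the components of $T(\partial M)$ with their weights, gives
\[
\int\prod_{k<K}h(x_{l+kn_0})\,du\le Ce^{\sigma N-cK}.
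\]
Apply Markov's inequality to each residue class modulo $n_0$, and repeat with $-\psi$. This proves \eqref{LD}.

By \eqref{ric}, $\log\Lambda_j=\sum_{l<j}\log\big((e_l+\alpha_l)/b_l\rho_{l+1}\big)$. Truncate $1/\cos\vf_{l+1}$ at $1/r$, and replace $e_l$ by the slope obtained from slope $1$ at time $l-n_0$. By \eqref{UI} and \eqref{hyp} the error is at most $(\beta_1+C\vt^{n_0})N+O(1)$. What remains is a Birkhoff sum of a bounded function. As $f\to0$ this function converges, locally uniformly off a closed null set, to a function with mean close to $\lambda$. So it lies between two fixed continuous functions with means close to $\lambda$, and \eqref{LD} gives (G2). Negative times are treated by reversing time.

For (G3) take first $f=0$. Apply Lemma \ref{circle}(a), in both time directions, to the circles with $\kappa<\cos\vf<2\kappa$. For small $\kappa_0$, half of each circle satisfies the inequalities required of $x_{j+1}$ at a clean time. So the points $x_j$ which satisfy these inequalities for all $i\in\mathbb Z$ have measure at least $4c_0\kappa^2$. Hence for any $n_0$ there is a continuous $\psi$ with $0\le\psi\le1$ and $m(\psi)\ge3c_0\kappa^2$, on whose support the inequalities hold for $|i-j|\le n_0$ and all small $f$. By \eqref{LD}, each block contains $2c_0\kappa^2\st1$ times with $\psi(x_j)>0$.

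If such a time is not clean, it is spoiled by some $i$ with $\cos\vf_i\le\vt^{n_0/20}$. Each $i$ spoils at most $C\log(1/\cos\vf_i)$ times. By \eqref{UI}, for large $n_0$ at most $c_0\kappa^2\st1$ times are spoiled.
\end{proof}

\begin{lemma}\label{near}
Let $u$ be good for the parameter $t$.
\begin{enumerate}[(a)]
\item If $|j|\le N$ and $r=|\tilde u-u|+|\tilde t-t|\le\eps_*e^{-\lambda|j|}$, the two orbits have the same itinerary between times $0$ and $j$, and their positions differ by $O^*(re^{\lambda|j|})$. For $j\ge1$, the curve described by $x_j$ is a graph $\vf=p(s)$ over an interval of length $c\eps$ around $s_j(u)$. On it all derivatives of $p$ are bounded, and $|du/ds|\approx e^{-\lambda j}$ has bounded distortion.
\item Let $1\le i<j\le N$. The maps $T^{j-i}$ and $T^{i-j}$ are smooth on the balls of radius $\eps_*e^{-\lambda(j-i)}$ around $x_i(u)$ and $x_j(u)$ respectively, with derivatives $O^*(e^{\lambda(j-i)})$. The corresponding segments lie in the family of Lemma \ref{cont}(a).
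\item Let $\delta^{600}\le r\le\delta$ and $\st{600}<j\le N$. Then
\[
\big|\{\tilde u:|x_j(\tilde u)-x_j(u)|\le r\}\big|\preceq r^2 .
\]
If such a $\tilde u$ is good, the two graphs satisfy $\|p-\tilde p\|_{C^5}\preceq r^{0.99}$ on an interval of length $\eps_*$ around $s_j(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the family of Lemma \ref{cont}(a), at fixed $t$, the position $s_l$ moves by at most $Cc\eps(\vt^{l-i}+\vt^{j-l})$. By \eqref{ric} and \eqref{hyp}, the expansion between any two times changes by a bounded factor. A change of $t$ multiplies it by $\exp O(N|\tilde t-t|/\eps)$. So (G2) gives $|\partial x_l/\partial s_j|\approx e^{-\lambda(j-l)}$. The vectors $\partial x_l/\partial s_i$ and $\partial x_l/\partial s_j$ are uniformly transverse, and the $m$-area they span is independent of $l$ up to a factor $e^{\sigma N}$. Hence $|\partial x_l/\partial s_i|\approx e^{-\lambda(l-i)}$. This proves (a) and (b).

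For (c), take the smallest $i$ with $r\le\eps_*e^{-\lambda(j-i)}$. Then $e^{-\lambda(j-i)}\approx r$. The preimage at time $i$ of the ball of radius $r$ lies within $O^*(r^2)$ of the stable curve on which $s_j=s_j(u)$. Lemma \ref{circle}(a) gives the measure estimate.

Next move $u$ and $\tilde u$ so that $s_j$ takes the same value for both, in an interval of length $\eps_*$. The two segments from time $i$ to time $j$ stay in the same family, in which $|\partial\vf_j/\partial s_i|\preceq r$. So $|p-\tilde p|\preceq r$. Interpolation with the bound on the derivatives of order $500$ finishes the proof.
\end{proof}

\subsection{Non-concentration due to grazing collisions}\label{ss4}
The sum $\Theta$ in the next lemma will turn out to be the infinitesimal stable holonomy. The lemma says that its derivative is rarely close to a given smooth function.

\begin{lemma}\label{QNI}
If $\kappa$ is small, there is $c_*\in(0,1)$, independent of $\gamma$ and $\eta$, with the following property. Let $j_1\ge1$, $j_2=j_1+\st{10}$ and $j_2+\st1+2\le j_3\le N$. Put
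\[
L=e^{\lambda j_1},\qquad\Theta=\sum_{j_1\le i<j_3}\omega_i .
\]
Let $P$ be an interval of length $\eps_*e^{-\lambda j_2}$ containing a good point. Let $w,H$ be smooth functions on $P$ with
\[
\tfrac12\le w\le2,\qquad|w^{(r)}|\le(\delta^{-3}L)^r\quad(1\le r\le4),\qquad|H'''|\preceq\delta^{-19}L^2 .
\]
Then the good points of $P$ at which
\begin{equation}\label{sub}
|H+(w\Theta)'|\preceq\delta^{15}/L
\end{equation}
have measure $O^*(\delta^{c_*}|P|)$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\kappa_0$ but not on $\kappa$.

\emph{Step 1: one clean time.} Fix $j\in[j_2,j_2+\st1)$ and an interval $V\subset P$ whose image is a component at time $j$ of the curve $x_{j_2}(P)$. Write $y=\cos\vf_{j+1}$. The part of $V$ where $\kappa<y<2\kappa$ consists of boundedly many intervals $I$, on each of which the next scatterer is fixed. Their lengths are $O(\kappa^2/\Lambda_j)$.

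Suppose that $I$ contains a good point for which $j$ is clean. Then the bounds on $\cos\vf_i$ for $i\le j$ hold on all of $I$, up to a constant. Let $U$ be the value of $J_j/\Lambda_j$ at this point. Since $\delta^{-10}L\preceq\Lambda_j\preceq\delta^{-11}L$, the right side of \eqref{sub} is less than $U$, and
\[
|H'''|\le U\Lambda_j^3,\qquad\delta^{-3}L\le\Lambda_j .
\]
We split $\Theta$ into three parts.

For $i<j$, cleanness and \eqref{hyp} give
\[
D_{i+1}\le C\Lambda_i\vt^{-(j-i)/10},\qquad\omega_i\le CJ_i\Lambda_i^{-2}\vt^{-(j-i)/20}.
\]
Hence $\omega_iD_{i+1}^4\le CU\Lambda_j^3\vt^{j-i}$. Also $(\delta^{-3}L)^4\sum_{j_1\le i<j}\omega_i\preceq\delta^{-12}L^2$, which is less than $U\Lambda_j^3$. By Lemma \ref{der}, the function $H+(w\sum_{j_1\le i<j}\omega_i)'$ has third derivative $O(U\Lambda_j^3)$ on $I$. So it equals a quadratic polynomial in $u$ up to $O(U)$.

For $i\ge j+2$, at any point of $I$ for which $j$ is clean,
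\[
\Lambda_i\ge c\kappa^{-1}\vt^{-(i-j)}\Lambda_j,\qquad
D_{i+1}\le C\kappa^{-2}\Lambda_j+C\Lambda_i\vt^{-(i-j)/10}.
\]
Therefore $|(w\omega_i)'|\le CU\vt^{(i-j)/2}$, and these terms contribute $O(U)$.

The two remaining terms are singular. By \eqref{ric},
\[
\omega_j+\omega_{j+1}=\frac{J_j\,Q}{\rho_j\Lambda_j^2},\qquad
Q=\frac1{e_j+\alpha_j}+\frac{J(x_j)\,b_j^2\rho_j\rho_{j+1}}{(e_j+\alpha_j)^2(e_{j+1}+\alpha_{j+1})}.
\]
Here $Q$ is a smooth function of $(s_j,s_{j+1},s_{j+2},e_j)$. We have $\partial Q/\partial s_{j+2}=O(y)$, and $s_{j+2}'=O(\Lambda_j/y)$ at clean points. So, up to $O(U)$, only the variable $s_{j+1}$ contributes to the derivative.

When $f=0$ and $\vf_{j+1}=\pm\pi/2$, the derivatives in $s_{j+1}$ of $\ell_j$, $\rho_{j+1}$ and $\rho_j$ are $\pm R$, $\mp R$ and $0$, where $R=R(s_{j+1})$. Moreover $e_{j+1}+\alpha_{j+1}=2$. Thus
\[
\frac{\partial Q}{\partial s_{j+1}}=\frac{\rho_j}{\ell_j^2(e_j+\alpha_j)^2}\Big(\pm R\mp\frac R2\Big)\ne0 .
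\]
By continuity this derivative is bounded away from zero for small $f$ and $\kappa$. It is constant on $I$ up to $O(\kappa)$, because at $y=0$ it does not involve $s_{j+2}$.

By \eqref{ric}, each of $ys_{j+1}'$ and $(y^2)'$ equals, up to a factor $1+O(\kappa)$, a constant whose modulus is comparable to $\Lambda_j$. So there is an affine function $z$ of $u$, with slope of modulus comparable to $\Lambda_j$, such that $z=y^2+O(\kappa^3)$ on $I$. Then $1/y=z^{-1/2}+O(1)$, and
\[
\big(w(\omega_j+\omega_{j+1})\big)'=U\big(C_Iz^{-1/2}+O(1)\big),\qquad c\le|C_I|\le C .
\]

We conclude that a good point of $I$ which satisfies \eqref{sub}, and for which $j$ is clean, satisfies
\[
|C_Iz^{-1/2}+q_I(z)|\le C,
\]
where $q_I$ is a fixed quadratic polynomial. The third derivative of $C_Iz^{-1/2}+q_I$ has modulus at least $c\kappa^{-7}$. So $z$ lies in boundedly many intervals of total length at most $C\kappa^{7/3}$.

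Let $E_j\subset P$ be the union of the corresponding intervals of $u$, over all $I$ and $V$. Its image meets each component at time $j$ in boundedly many arcs, of total length at most $C\kappa^{7/3}$.

\emph{Step 2: many clean times.} Let $n_1$ be minimal with $\vt^{n_1}\le\kappa^3$. Take $r$ times in $[j_2,j_2+\st1)$ with gaps at least $n_1$. Apply Lemma \ref{known}(a) to the arcs selected at each of these times in turn. The intersection of the $r$ corresponding sets $E_j$ then has measure $O^*((C\kappa^{7/3})^r|P|)$.

By (G3), every good point satisfying \eqref{sub} lies in such an intersection with $r=\lfloor c_0\kappa^2\st1/n_1\rfloor$. There are at most $\binom{\st1}{r}\le(Cn_1\kappa^{-2})^r$ choices of the times. Choose $\kappa$ so small that $Cn_1\kappa^{1/3}\le\frac12$. The total measure is $O^*(2^{-r}|P|)$, as required.
\end{proof}

\subsection{Fourier decay along the singularity set}\label{ss5}
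Let $\phi$ be an observable and put $\Phi=\phi\circ T-\phi$. Then $\mu(\Phi)=0$.

\begin{proposition}\label{fourier}
Let $\eta_0N\le n\le N$, $F(u)=\Phi(x_{n-2}(u))$ and $h=e^{-\lambda(1-\beta)n}$. For any disjoint intervals $I\subset\partial M$ of length at least $h$,
\[
\sum_I\sup_{\xi\in\mathbb R}\Big|\int_IF(u)e^{i\xi u}\,du\Big|\le Ce^{-cN}.
\]
\end{proposition}

\begin{proof}
We take $\beta\le\frac14$, and $\gamma$ so small that $\st{1000}\le\beta\eta_0N$. Fix a frequency for each $I$, and denote it by $\xi(u)$ for $u\in I$. We use several partitions of $\partial M$ into equal intervals of length at most $\delta h$. The intervals which contain no good point, or contain an endpoint of some $I$, have total length $O(e^{-cN})$. We discard them.

\emph{Step 1: low frequencies.} Suppose $|\xi|\le\delta^{100}e^{\lambda n}$ on $I$. Put $j=n-\st{90}$ and use intervals of length $\eps_*e^{-\lambda j}$. On each of them $\xi u$ varies by $O(\delta^{10})$. By Lemmas \ref{der} and \ref{near}(a), $x_j$ maps it onto an unstable curve of length $\approx1$, with speed constant up to a factor $1+O(\eps)$. By Lemma \ref{known}(b), the mean of $F$ on it is $O(\eps)+O^*(\delta^c)$. So we may assume $|\xi|>\delta^{100}e^{\lambda n}$ everywhere.

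\emph{Step 2: resonant points.} Put
\[
j_3=n-\st{400},\qquad j_1=j_3-\st{482},\qquad j_2=j_1+\st{10}.
\]
For good $u$ define
\[
F_u(x)=F\big(u+x/s_{j_3}'(u)\big)\quad(|x|\le\delta^{250}),\qquad\nu(u)=\xi(u)/s_{j_3}'(u).
\]
Then $|\nu(u)|\succeq\delta^{-300}$. Let $\widehat F_u(\nu)$ be the mean of $F_u(x)e^{i\nu x}$. On intervals of length $\delta e^{-\lambda j_3}$, the function $s'_{j_3}$ is constant up to a factor $1+O^*(\delta)$. Averaging over translates, it therefore suffices to bound the integral of $|\widehat F_u(\nu(u))|$ over the good points.

Let $\eps_1=e^{-c_1N/2}\ge\eps$. Call a good point $u$ \emph{resonant} if $|\widehat F_u(\nu(u))|\ge\eps_1$, and if $u+x/s'_{j_3}(u)$ is good for all but a proportion $c\eps_1$ of the $x$. By Lemma \ref{good} and Markov's inequality, the second condition fails on a set of measure $O(\eps_1)$. It remains to show that the set $\mathcal R$ of resonant points is exponentially small.

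Divide $M$ into squares of side $\delta^{500}$. Let $u,\tilde u\in\mathcal R$ have their images at time $j_3$ in the same square. By Lemmas \ref{der} and \ref{near}(c), the images at time $j_3$ of $u+x/s'_{j_3}(u)$ and $\tilde u+x/s'_{j_3}(\tilde u)$ are within $\delta^{490}$ of each other. If the first of these points is good, Lemma \ref{near}(b) gives $|F_u(x)-F_{\tilde u}(x)|\le\delta^{80}$. Hence $|\widehat F_u(\nu(\tilde u))|\ge\eps_1/2$.

By Plancherel's theorem, and since $\widehat F_u$ has Lipschitz constant $C\delta^{250}$, the set $\{|\widehat F_u|\ge\eps_1/2\}$ is covered by $C\eps_1^{-3}$ intervals of length $\delta^{-250}$. So $\mathcal R$ splits into $O^*(\delta^{-1000})$ classes, and any two points in one class satisfy
\begin{equation}\label{pair}
|x_{j_3}(u)-x_{j_3}(\tilde u)|\le C\delta^{500},\qquad
\big|\log|\nu(u)/\nu(\tilde u)|\big|\preceq\delta^{50}.
\end{equation}
Let $\mathcal P$ be the set of pairs of good points satisfying \eqref{pair}. By the Cauchy--Schwarz inequality, $|\mathcal R|^2\preceq\delta^{-1000}|\mathcal P|$. We shall prove that
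\begin{equation}\label{goal}
|\mathcal P|\preceq\delta^{1000+c_*}.
\end{equation}

\emph{Step 3: counting pairs.} Use the partition into intervals $P$ of length $\eps_*e^{-\lambda j_2}$, and choose a good point $u_P$ in each. Suppose $P\times\tilde P$ meets $\mathcal P$. By Lemma \ref{near}(b), the two points of such a pair are at distance $O^*(\delta^{18})$ at time $j_1$. By Lemma \ref{near}(c), the images of $P$ and $\tilde P$ at that time lie on graphs $p$ and $\tilde p$ whose difference $\Delta=\tilde p-p$ satisfies $\|\Delta\|_{C^5}\le\delta^{17}$. Put $r(P,\tilde P)=|\Delta(s_{j_1}(u_P))|$. Then $r(P,\tilde P)\preceq\delta^{18}$.

For fixed $P$ and $\delta^{19}\le r\le\delta^{17}$,
\begin{equation}\label{count}
\#\{\tilde P:r(P,\tilde P)\le r\}\preceq re^{\lambda j_1}.
\end{equation}
Indeed, each such $\tilde P$ provides an interval of length $\approx re^{-\lambda j_1}$ which is mapped within $Cr$ of $x_{j_1}(u_P)$. This interval lies within $O^*(|\tilde P|)$ of $\tilde P$, so these intervals overlap $O^*(1)$ times. Now use Lemma \ref{near}(c).

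Let $u\in P$ have a partner in $\tilde P$, and put $s=s_{j_1}(u)$. Continue its segment from time $j_1$ to time $j_3$ so that it starts on the graph of $p+v\Delta$, $0\le v\le1$, keeping $s_{j_3}$ fixed. Let $\pi_v(s)$ be the new initial position, and let $\hat u$ be the tangency which corresponds to $\pi_1(s)$ on $\tilde p$. By Lemma \ref{near}(b) and local uniqueness, every partner $\tilde u\in\tilde P$ of $u$ satisfies
\begin{equation}\label{hat}
|\tilde u-\hat u|\preceq\delta^{500}e^{-\lambda j_3},\qquad
\big|\log\big(\Lambda_{j_3}(\tilde u)/\Lambda_{j_3}(\hat u)\big)\big|\preceq\delta^{500}.
\end{equation}
By \eqref{count} and \eqref{hat}, the pairs with $r(P,\tilde P)\le\delta^{19}$ have measure $O^*(\delta^{19+482+500})$.

We claim that if $r(P,\tilde P)>\delta^{19}$, then the points of $P$ with a partner in $\tilde P$ have measure $O^*(\delta^{c_*}|P|)$. The remaining pairs then have measure $O^*(\delta^{c_*+18+482+500})$, and \eqref{goal} follows.

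\emph{Step 4: proof of the claim.} Let $G(s)$ and $\tilde G(s)$ be the functions $-\log\Lambda_{j_1}$ on the two graphs. Their derivatives in $s$ are $O^*(1)$, by Lemma \ref{der}. The chain rule gives
\[
\log\frac{\Lambda_{j_3}(u)}{\Lambda_{j_3}(\hat u)}=\tilde G(\pi_1(s))-G(s)+\log\partial_s\pi_1(s).
\]
Put $\zeta=\partial_v\pi_v|_{v=0}$. By Lemma \ref{cont}(a) and \eqref{ric}, the second derivatives in $v$ of $\pi_v$ and $\log\partial_s\pi_v$ are $O^*(\delta^{34})$. So \eqref{pair} and \eqref{hat} imply
\[
\big|\tilde G-G-c_{P\tilde P}+\zeta\,\partial_s\tilde G+\partial_s\zeta\big|\preceq\delta^{34},
\]
where $c_{P\tilde P}=O(N)$ is the logarithm of the ratio of the moduli of the two frequencies. Let $\chi$ be $e^{\tilde G}$, normalised to equal $1$ at $s_{j_1}(u_P)$. Then
\begin{equation}\label{lin}
\big|\chi\,(\tilde G-G-c_{P\tilde P})+\partial_s(\chi\zeta)\big|\preceq\delta^{34}.
\end{equation}

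To compute $\zeta$, let $\zeta_i$ be the shift which keeps $s_i$ fixed, so that $\zeta_{j_1}=0$ and $\zeta_{j_3}=\zeta$. The corresponding variation of $x_i$ is a vertical vector $(0,\Delta_i)$. Comparing areas at times $j_1$ and $i$ gives
\[
\rho_i\,(\partial_ss_i)\,\Delta_i=\rho_{j_1}\Delta\,J_i/J_{j_1}.
\]
By \eqref{flight}, $s_{i+1}$ is fixed when $d\vf_i=-\alpha_ids_i$. Hence $\zeta_{i+1}-\zeta_i=-\Delta_i/\big((e_i+\alpha_i)\partial_ss_i\big)$. Summing over $i$,
\[
\zeta=-\frac{\rho_{j_1}\Lambda_{j_1}^2\,\Delta}{J_{j_1}}\;\Theta .
\]
Write $\chi\zeta=w_0w\Theta$, with $w_0$ constant and $w(u_P)=1$. Since $r(P,\tilde P)>\delta^{19}$, we have $|w_0|\succeq\delta^{19}L^2$. Since $\|\Delta\|_{C^5}\le\delta^{17}$, the function $w$ satisfies the hypotheses of Lemma \ref{QNI}. Multiply \eqref{lin} by $s'_{j_1}/w_0$. The result is \eqref{sub}, with a function $H$ such that $|H'''|\preceq\delta^{-19}L^2$. Lemma \ref{QNI} proves the claim.
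\end{proof}

\subsection{Linear response derivation}\label{ss6}
Consider segments $x_0,\dots,x_N$ with $x_0\in M$, and let $Z$ denote differentiation in $t$ at fixed $s_0$ and $s_N$.

Suppose that a flight passes at a small distance $z$ from a third scatterer. Its curvature is smaller than that of the scatterer, so the closest point is unique and nondegenerate. This point and the sense of motion determine an element $u\in\partial M$. The pair $(u,z)$ gives coordinates for such flights, in which $dm=\Omega\,du\,dz$. Both $z$ and $\Omega$ are smooth functions of $t$ and of the endpoints of the flight.

\begin{lemma}\label{formula}
Let $U$ be, for each itinerary, a smooth function of $(s_0,\dots,s_N,t)$. Then $\int U\,dm$ is a $C^1$ function of $t$, and
\begin{equation}\label{der-form}
\frac d{dt}\int U\,dm=\int\big(ZU+U\,Z\log W\big)\,dm+\sum_{k=0}^{N-1}\int_{\partial M}U\,\frac{\Omega\,Zz}{J_k}\,du .
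\end{equation}
Here $W$ is given by \eqref{W}. The $k$-th grazing term is evaluated on the segment whose flight from $x_k$ to $x_{k+1}$ touches a scatterer at $u$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Multiply $U$ by all the factors $\chi(\cos\vf_k/r)$ and $\chi(z/r)$. The product has compact support in the open set of pairs $(x_0,t)$ of positive clearance, where $(s_0,s_N,t)$ are local coordinates. So the derivative of its integral is given by the first term of \eqref{der-form}, applied to the product.

Let $r\to0$. The terms in which no cutoff is differentiated converge, since $\tan\vf_k\in L^{3/2}(m)$. The derivative of $\chi(\cos\vf_k/r)$ is $O(1/r)$ on a set of measure $O(r^2)$, so it contributes nothing. For the derivative of $\chi(z/r)$, change variables from $x_0$ to $(u,z/r)$. By Lemma \ref{circle}(a), the orbit of almost every tangency has positive clearance. Dominated convergence gives the grazing terms. All bounds are uniform in $t$, so \eqref{der-form} holds in integrated form. Its right side is continuous in $t$, because orbits of positive clearance persist and the integrands are uniformly integrable.
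\end{proof}

Put $g=1-J$ and $\Phi_N=\Phi\circ T^{N-2}$, and define
\[
K_N(t)=\int g\,\Phi_N\,dm\qquad(N\ge3).
\]
Since $\cL J=1$, we have $\cL^kg=\cL^k1-\cL^{k-1}1$. Hence $\|\cL^kg\|\le C\vt^k$ for $k\ge1$.

\begin{lemma}\label{bulk}
For $U=g\Phi_N$, the first term of \eqref{der-form} is $O(e^{(\sigma-c)N})$, uniformly in $t$. So is $K_N$.
\end{lemma}

\begin{proof}
Let $\Psi$ be localised at $k$ with constant $\Gamma$. We show that
\[
\int g\Psi\Phi_N\,dm,\qquad\int\Psi\Phi_N\,dm\ \ (k=0),\qquad\int g\Psi\,dm\ \ (k=N)
\]
are $O(\Gamma e^{(\sigma-c)N})$. Let $l=\lfloor aN\rfloor$ with $a$ small, $k'=\max(k-l,0)$ and $G=\Psi\circ T^{-k'}$.

By Lemma \ref{circle} and Fubini's theorem, outside a set of measure $Ce^{-cl}$ the next $2l$ steps have clearance at least $e^{-l}$, and $\prod1/\cos\vf_i\le C^l$ along them. Around such a point, by Lemma \ref{cont} and \eqref{ric}, $G$ oscillates by $O(\Gamma\vt^l)$ on a ball of radius $C^{-l}$. Convolution therefore gives a function $\tilde G$ with $\|\tilde G\|_{C^1}\le\Gamma C^l$ and $\|G-\tilde G\|_{L^1}\le C\Gamma e^{-cl}$. Approximate $\phi$ in the same way. If $k'=0$, absorb $g$ into $G$ and read $\cL^{k'}g$ as $1$. These replacements cost $O(\Gamma e^{\sigma N-cl})$. The first two integrals become
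\[
\int\tilde\phi\cdot\big(\cL^{N-1-k'}-\cL^{N-2-k'}\big)\big(\tilde G\,\cL^{k'}g\big)\,dm=O(\Gamma C^l\vt^N),
\]
by Lemma \ref{known}(c). The third becomes $\int\tilde G\,\cL^{k'}g\,dm=O(\Gamma C^l\vt^{N-l})$. For small $a$ this proves the assertion.

Now $Zg$ is localised at $0$, $Z\Phi_N$ is localised at $N$, and $Z\log W$ is described by Lemma \ref{cont}(c). Truncating $\tan\vf_k$ at $e^{a'N}$ costs $O(e^{(\sigma-a')N})$ and leaves a localised function with constant $Ce^{2a'N}$. Taking $a'$ small finishes the proof.
\end{proof}

\begin{lemma}\label{graz}
Let $S_k(t)$ be the $k$-th grazing term for $U=g\Phi_N$. Then $|S_k|\le Ce^{\sigma N}$ and
\[
\int_0^1|S_k(t)|\,dt\le Ce^{(\sigma-c)N}.
\]
Moreover $|S_k(t)-S_k(\tilde t)|\le Ce^{(\sigma-c)N}$ whenever $|t-\tilde t|\le e^{-2\lambda N}$.
\end{lemma}

\begin{proof}
Relabel the segment so that the tangency is at time $0$. It becomes $x_{-k-1},\dots,x_{-1},x_1,\dots,x_n$, with $n=N-k$. Then
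\[
S_k(t)=\int_{\partial M}a\,\tau\,F\,du,\qquad a=\cL^kg(x_{-1}),\quad\tau=\Omega\,Zz,\quad F=\Phi_N .
\]
If $k=0$ we take $a=1$ and include $g$ in $\tau$. We have $|a|\le Ce^{\sigma N}$, and $\tau$ is localised at time $0$. This gives the first bound. The last one follows from Lemmas \ref{good} and \ref{near}(a).

\emph{Case 1: $n<\eta_0N$.} Put $l=\lceil\eta_0N\rceil$ and divide $\partial M$ into intervals of length $e^{-3\lambda l}$. On an interval $I$ which contains a good point, $\tau F$ is constant up to $O(e^{-cN})$, by Lemma \ref{near}(a). The point $x_{-1}$ describes at most $C/\eps$ homogeneous stable curves, so $|\int_Ia\,du|\preceq\vt^k$ by Lemma \ref{known}(c). Fix $\eta_0<\frac12$ with $e^{3\lambda\eta_0}\vt^{1/4}<1$. Summing over $I$ gives $|S_k(t)|\le Ce^{(\sigma-c)N}$ for every $t$.

\emph{Case 2: $n\ge\eta_0N$.} Now $F$ is the function of Proposition \ref{fourier}. As $t$ varies, continue the future orbit of $u$ so that it starts on $\partial M$ and $s_n$ is fixed. Let $v^+$ be the velocity of $u$ in this continuation. Define $v^-$ in the same way, using the past orbit with $s_{-k-1}$ fixed. By Lemma \ref{cont}, $v^\pm$ are localised at time $0$, and the accelerations are bounded.

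In the coordinates $(u,z)$, the level curve of $s_{-k-1}$ is a divergent beam and the level curve of $s_n$ is a convergent beam. The curvatures of these beams are bounded away from $0$ and $\infty$. So their slopes $p^\mp=du/dz$ have opposite signs, and $|p^+-p^-|\ge c$. By the definition of $Z$ we have $Zu-v^\pm=p^\pm Zz$. Subtracting,
\begin{equation}\label{speed}
|\tau|\le C|v^+-v^-| .
\end{equation}

Let $h=e^{-\lambda(1-\beta)n}$. By Lemma \ref{near}(a), two good pairs $(u,t)$ at distance $O(h)$ have the same itinerary during $[-n/2,n/2]$, and their positions there differ by at most $e^{-\lambda n/5}$. So their values of $\tau$ and $v^\pm$ differ by $O(e^{-c_2n})$, where $c_2\le\lambda/5$ does not depend on $\beta$. Fix $\beta\le c_2/2\lambda$.

Consider a parameter interval $[t_0,t_0+h]$. Let $y$ range over the tangencies whose past segment at $t_0$ has clearance at least $\eps/2$, and let $u(y,t)$ be the continuation of the past. For each $t$ the map $y\mapsto u(y,t)$ is injective, and its image contains all good points. By Lemma \ref{cont} and \eqref{ric},
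\[
\partial_yu=1+O^*(h),\qquad a(u(y,t),t)=a(y,t_0)+O^*(h).
\]
Divide the range of $y$ into intervals $I$ of length $h$. For each $I$ let $\tau_I$ and $w_I$ be the values of $\tau$ and $v^+-v^-$ at some good pair $(u(y,t),t)$ with $y\in I$. If there is no such pair, put $\tau_I=w_I=0$.

Let $(u(y,t),t)$ be good, with $y\in I$. Continuing its future back to $t_0$ changes $F$ by $O(h)$, and leads to the point
\[
y-w_I(t-t_0)+O(he^{-c_2n}).
\]
The error here is $O(e^{-\lambda n-c_2n/2})$. Near the continued point, $F_0=F(\cdot,t_0)$ has Lipschitz constant $O^*(e^{\lambda n})$ on an interval of length $\approx e^{-\lambda n}$. Hence
\[
F(u(y,t),t)=F_0\big(y-w_I(t-t_0)\big)+O^*(e^{-c_2n/2}).
\]
The pairs which are not good are controlled by Lemma \ref{good}. We obtain
\[
\int_{t_0}^{t_0+h}|S_k|\,dt\le\sum_I|\tau_I|\int_0^h\Big|\int_Ia(y,t_0)F_0(y-w_It)\,dy\Big|\,dt+Che^{(\sigma-c)N}.
\]
The inner integral is a convolution evaluated at $w_It$. It only involves $F_0$ on the concentric interval $I^*$ of length $Ch$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the term indexed by $I$ is at most
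\[
|\tau_I|\Big(\frac h{|w_I|}\Big)^{1/2}\|a\|_{L^2(I)}\,\sup_\xi\Big|\int_{I^*}F_0e^{i\xi u}du\Big|
\le Che^{\sigma N}\sup_\xi\Big|\int_{I^*}F_0e^{i\xi u}du\Big| .
\]
Here we used \eqref{speed}, which also shows that the term vanishes if $w_I=0$. The intervals $I^*$ split into boundedly many disjoint families. Apply Proposition \ref{fourier} and sum over the parameter intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{formula}, \ref{bulk} and \ref{graz}, each $K_N$ is $C^1$. After decreasing $c$ and shrinking $\cU$,
\begin{equation}\label{KN}
\|K_N'\|_\infty\le CNe^{\sigma N},\qquad\|K_N'\|_{L^1}\le Ce^{-cN},
\end{equation}
and $K_N'$ oscillates by at most $Ce^{-cN}$ on intervals of length $e^{-2\lambda N}$. If $\sigma<c/2p$, interpolation shows that $\|K_N'\|_{L^p}$ decays exponentially.

Put $a_n=\int\phi\circ T^n\,dm$, so that $a_n\to\mu(\phi)$. A change of variables gives $a_n-a_{n-1}=\int g\,\phi\circ T^n\,dm$. Hence $K_N=a_{N-1}-2a_{N-2}+a_{N-3}$, and summation gives
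\begin{equation}\label{series}
a_n=a_0-\sum_{N\ge3}\min(N-2,n)\,K_N,\qquad
\mu(\phi)=a_0-\sum_{N\ge3}(N-2)\,K_N .
\end{equation}
The function $a_0$ is $C^1$ by Lemma \ref{formula}. This proves (a), and the exponential convergence of \eqref{resp} in $L^p$.

For (b) we treat all observables together. Extend smooth functions on $M$ to periodic functions of $\vf$. Let $\psi_\nu$ run through the trigonometric monomials, for both types of observables, and put
\[
\bar K_N=\sum_\nu(1+|\nu|)^{-6}\,|K_N'(\psi_\nu)| .
\]
Our estimates are linear in $\|\psi\|_{C^2}$. So $\bar K_N$ satisfies \eqref{KN} and the oscillation bound, and $|K_N'(\psi)|\le C_\psi\bar K_N$ for every smooth $\psi$.

Let $\mathcal E_N$ be the set of $t$ which lie in some interval where the mean of $\bar K_N$ exceeds $e^{-cN/2}$. By the oscillation bound we may take these intervals of length at least $e^{-2\lambda N}$, at the cost of halving the threshold. By Vitali's lemma, $\mathcal E_N$ is covered by such intervals $I$ of total length at most $Ce^{-cN/2}$. Thus
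\[
\sum|I|^d\le Ce^{2\lambda(1-d)N-cN/2},
\]
and $\mathcal E=\limsup\mathcal E_N$ has dimension at most $d_0=1-c/4\lambda$.

If $t\notin\mathcal E$, then for large $N$ all difference quotients of $K_N$ at $t$ are $O(e^{-cN/2})$. So both series in \eqref{series} can be differentiated term by term at $t$. This proves (b), with exponential convergence. The statement about $\hat\mu_t$ follows, since $\mu_t(\ell_t)$ is bounded away from zero.
\end{proof}

\section{A family of billiards satisfying assumptions (A1)--(A3)}\label{sec4}

A particle of unit speed in a constant electric field $E\in\mathbb R^2$, with a Gaussian thermostat, obeys $\ddot q=E-(E\cdot\dot q)\dot q$. This corresponds to the force
\[
f(q,\theta)=E\cdot\bn^\perp(\theta),
\]
which lies in $\cU$ for small $|E|$. The current is $\mathbf j(E)=\hat\mu_E(\bn)$.

For a concrete table take a disc of radius $0.4$ centred at $(0,0)$ and a disc of radius $0.2$ centred at $(\frac12,\frac12)$. They are disjoint. Together they block the horizontal and vertical directions, and the larger one blocks all other directions. So (A1) and (A2) hold.

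\begin{corollary}
For every table satisfying (A1) and (A2), and every $p\in(2,\infty)$, there is $E_0>0$ such that $\mathbf j\in W^{1,p}(\{|E|<E_0\})$. The current is Fr\'echet differentiable at almost every such $E$. Its restriction to any segment in this disc is differentiable outside a set of Hausdorff dimension at most $d_0<1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} along segments. The $L^p$ bound is uniform over the segments parallel to the axes, parametrised by arclength. So $\mathbf j\in W^{1,p}$, by Fubini's theorem. A continuous function of two variables in $W^{1,p}$, with $p>2$, is differentiable almost everywhere.
\end{proof}

\section{Concluding remarks}\label{sec5}

In \cite{BG} the cusp helps by making the invariant density smoother. In a billiard the grazing singularity plays two roles. It creates the boundary terms in \eqref{der-form}, which are the obstruction to linear response. It also produces the term $z^{-1/2}$ in Lemma \ref{QNI}, which prevents these boundary terms from resonating. This term is present on every dispersing table, and this is why no genericity assumption is needed.

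Theorem \ref{main} excludes a current which is nowhere differentiable, or which has a singular part in its derivative. It is compatible with the irregular derivative observed in \cite{BDL}. We average over the parameter only in Case 2 of Lemma \ref{graz}. To show that $\mathcal E$ is empty, it would suffice to prove that the grazing terms decay exponentially, uniformly in the force. This remains open, as do the cases of large forces and of infinite horizon.

\end{document}
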